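\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\def\Z{{\bf Z}}
\def\O{\mathcal O}
\def\P{\mathbb P}
\def\EE{\mathbb E}
\def\past{\mathcal P}

\begin{document}
\title{The Burau representation modulo five has arithmetic image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Burau representation of the four string braid group, reduced
modulo $5$, maps onto a subgroup of finite index in the unitary group of Squier's form.
This settles a problem left open by Cooper and Long. The tools are a conformal measure
on the boundary of a Euclidean building and a projection argument which forces the
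growth rate of the image to jump.
\end{abstract}

\section{Introduction}

The reduced Burau representation $\beta_n\colon B_n\to GL(n-1,\Z[t,t^{-1}])$ is unfaithful
for $n\ge5$ \cite{Bi} and, according to the recent preprint \cite{BBB}, faithful for $n=4$.
(We use neither fact.) Much less is known about its image; see \cite{Le} for recent work.
Cooper and Long \cite{CL1,CL2} studied the reduction $\beta_4\otimes\Z_p$, where $\Z_p$ is the
field with $p$ elements. They compared its image with the group $Isom_J(\Delta(p))$ of all
matrices over $\Z_p[t,t^{-1}]$ which preserve Squier's form $J$ \cite{Sq}. Both groups act on a
Euclidean building $\Delta(p)$. For $p=2$ and $p=3$ they showed that the index is finite and
the representation unfaithful, while for $p=5$ they could decide neither point.

The best result since then is due to Gibson, Williamson and Yacobi \cite{GWY}, who found
braids in the kernel of $\beta_4\otimes\Z_5$ by a computer search. A kernel element does not
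tell us how large the image is, and as far as we know the following has remained open.

\begin{question}[{\cite[Section 3]{CL2}}]
Does the image of $\beta_4\otimes\Z_5$ have finite index in $Isom_J(\Delta(5))$?
\end{question}

\begin{theorem}\label{main}
The image of $\beta_4\otimes\Z_5$ has finite index in $Isom_J(\Delta(5))$. Its projective image
$\Gamma$ is a lattice in $PGL(3,\Z_5((t^{-1})))$.
\end{theorem}

The proof needs no computer. It recovers the theorem of \cite{GWY} in a stronger form:

\begin{corollary}\label{cor}
The group $\Gamma$ has property {\rm(T)} and is not finitely presented. The kernel of
$\beta_4\otimes\Z_5$ is nontrivial, and is not the normal closure of any finite set of braids.
\end{corollary}

We do not settle the case of larger primes; see Section \ref{large}.

To describe the approach we need some notation. Put $q=5$, $\pi=1/t$, $K=\Z_5((\pi))$ and
$\O=\Z_5[[\pi]]$, with $|t|=q$. Logarithms are to base $q$, and $K^3$ has the maximum norm.
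Points of the projective plane are represented by vectors of norm one, and the {\em residue}
of a point or line is its reduction modulo $\pi$. Its class modulo $\pi^k$, a ball of radius
$q^{-k}$, is written $[\,\cdot\,]_k$. Set
\[
E(y,x)=y_1x_1+y_2x_2+y_3x_3+y_1x_2-y_2x_1,\qquad \langle y,x\rangle=E(y,x)+\pi E(x,y).
\]
The six {\em roots} are
\[ s_1=(1,0,1),\ \ s_2=(0,1,1),\ \ s_3=(-1,0,1),\ \ s_4=(0,-1,1),\ \ d_\pm=(1,\pm1,0). \]
Let a bar denote the substitution $t\mapsto1/t$. For a root $e$ define $\sigma_e$ by the first of
the following formulae; the other three follow from it.
\begin{equation}\label{sigma}
\begin{aligned}
\sigma_ex&=x-\tfrac t2\langle e,x\rangle e,&\qquad \bar\sigma_ey&=y-\tfrac12\langle y,e\rangle e,\\
\sigma_e^{-1}x&=x-\tfrac12\langle e,x\rangle e,& \bar\sigma_e^{-1}y&=y-\tfrac t2\langle y,e\rangle e.
\end{aligned}
\end{equation}
In the basis $s_1,-s_2,s_3$ the maps $\sigma_{s_1},\sigma_{s_2},\sigma_{s_3}$ are the Burau matrices,
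and Squier's unitarity reads $\langle\bar gy,gx\rangle=\langle y,x\rangle$. We have
$\sigma_{s_3}\sigma_{s_2}\sigma_{s_1}=-t\rho$, where $\rho(X,Y,Z)=(Y,-X,Z)$, and
$\sigma_{s_2}\sigma_{s_1}\sigma_{s_2}^{-1}=\sigma_{d_-}$. So $\Gamma$ contains $\rho$ and all six
$\sigma_e$, which are the generators of Birman, Ko and Lee \cite{BKL}.

A matrix $g$ has {\em type} $(a,b)$ if its elementary divisors over $\O$ are proportional to
$t^a,1,t^{-b}$ with $a,b\ge0$. Its {\em length} is $|g|=a+b=\log\|g\|\|g^{-1}\|$. For unitary $g$
we have $\|g^{-1}\|=\|\bar g\|$, so $|g|$ is the span of the exponents of $t$ occurring in $g$.
Hence $Isom_J(\Delta(5))$ has discrete image in $PGL(3,K)$. Define
\[ \delta=\limsup_{n\to\infty}\frac1n\log\#\{g\in\Gamma:|g|\le n\}. \]
The theorem comes from two estimates.

\begin{proposition}\label{lower}
$\delta>1$.
\end{proposition}

\begin{proposition}\label{gap}
$\delta$ does not lie in the interval $(1,3/2]$.
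\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G=PGL(3,K)$. Oh \cite[Theorem 1.1]{Oh} shows that in a unitary representation of $G$
with no nonzero $PSL(3,K)$--fixed vector, the matrix coefficients of $PGL(3,\O)$--fixed vectors
are $O((1+|g|)q^{-|g|/2})$. If $\Gamma$ has infinite covolume, this applies to the characteristic
function of $\Gamma\,PGL(3,\O)$ in $L^2(\Gamma\backslash G)$. The elements of $G$ of type $(a,b)$ form
a set of volume $O(q^{2(a+b)})$. The integral of the matrix coefficient over this set is a fixed
multiple of the number of elements of $\Gamma$ in it. Thus $\delta\le3/2$, contrary to the two
propositions.

So $\Gamma$ is a lattice, and has finite index in every discrete group containing it. Finally,
the unitary scalars are $\pm t^k$, and $t^4$ lies in the image of $B_4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Lattices in $G$ have property (T) \cite{BHV}. By a theorem of Bux and Wortman \cite{BW}, an
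$S$--arithmetic subgroup of an isotropic, absolutely almost simple group over a global
function field is not of type $FP_k$, where $k$ is the sum of the local ranks over $S$.
Apply this to the special unitary group over $\Z_5[t+t^{-1}]$. The vector $s_1+2s_3$ is isotropic
and $k=2$, so $\Gamma$ is not finitely presented. Nor is the linear image, a central extension of
$\Gamma$ by a finitely generated group. Since $B_4$ is finitely presented, the rest follows.
\end{proof}

Proposition \ref{lower} is a finite calculation near the identity vertex of the building.
The idea of Proposition \ref{gap} is that the product of two long elements is unusually short
when a repelling point of the first nearly lies on an attracting line of the second. If
$\delta>1$, such products outnumber the elements available at that length, unless $\delta$ is
already large.

Several ingredients have well known models. The measure in Section \ref{link} is of
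Patterson--Sullivan type, and the semigroups in Section \ref{free} are like those of Benoist and
Quint; see \cite{Qu}. The dimension calculation follows the Ledrappier--Young method of
\cite{FH,LL,Ra}, and a real counterpart of its conclusion is in \cite{LPX}. We also borrow from
Orponen's work on radial projections \cite{Or}, the high--low method for incidences \cite{CPZ},
and local entropy averages \cite{HS}. Those papers work over the reals, and we prove what we need
here. Gaps like that of Proposition \ref{gap} can fail for other Lie groups \cite{FO}; our proof
uses special features of $\Gamma$.

\section{The link of the identity}\label{link}

A {\em flag} is a pair $\xi=(x,y)$ of projective points over $K$ with $\langle y,x\rangle=0$. We think
of $y$ as a label for the line $\langle y,\cdot\rangle=0$. The group acts by $g\xi=(gx,\bar gy)$, and we put
\[ b(g,\xi)=\log\frac{|gx|\,|\bar gy|}{|x|\,|y|}. \]
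Over $\Z_5$ the line with label $y$ is $y^\perp=\{x:E(y,x)=0\}$. The residues of flags are the edges of
the link of the identity vertex. Let $r(X,Y,Z)=(-X,Y,Z)$. Then $\vartheta(g)=r\bar gr$ sends
$\sigma_e$ to $\sigma_{re}^{-1}$, so it is a length preserving automorphism of $\Gamma$. It is compatible
with the involution $\vartheta(x,y)=(ry,rx)$ of flags.

The next lemma is read off from \eqref{sigma}.

\begin{lemma}\label{cases}
Let $e$ be a root, and let $\xi$ and $\sigma_e\xi$ have residues $(x,y)$ and $(x',y')$.
\begin{enumerate}
\item[\rm(i)] If $x\notin e^\perp$, then $b(\sigma_e,\xi)=1$, $x'=e$ and $y'=y-\frac12E(y,e)e$.
\item[\rm(ii)] If $x\in e^\perp$ and $y\ne e$, then $b(\sigma_e,\xi)=0$, $x'\ne e$ and $y'$ labels the line $ex$.
\item[\rm(iii)] If $y=e$, then $b(\sigma_e,\xi)=-1$, $x'\neq e$ and $e\notin y'^\perp$.
\end{enumerate}
In the last two cases $x'$ lies on the line $ex$.
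\end{lemma}

The rest of this section proves Proposition \ref{lower}. Suppose that $\delta\le1$.

Let $\nu_0$ be the $GL(3,\O)$--invariant probability on flags. The integral
$\int q^{-b(g,\xi)}d\nu_0$ is Harish-Chandra's function, and is $O((1+|g|)^3q^{-|g|})$ by \cite{Ma}.
So for each $\epsilon>0$ the measure
$\sum_{g\in\Gamma}q^{-\epsilon|g|}g_*(q^{-b(g,\cdot)}\nu_0)$ is finite. Normalise it and take a weak limit as
$\epsilon\to0$. Since $\big||hg|-|g|\big|\le|h|$, we obtain a $\vartheta$--invariant probability $\nu$ with
\begin{equation}\label{conf}
\nu(gA)=\int_Aq^{-b(g,\xi)}\,d\nu\qquad(g\in\Gamma).
\end{equation}
We show that no such measure exists.

Write $\nu(x,y)$ for the mass of the flags with residue $(x,y)$, and $N(x)=\sum_y\nu(x,y)$. Let $e$ be a
root, let $f\in e^\perp$, and let $f'$ label the line $ef$. By Lemma \ref{cases}, $\sigma_e$ maps
\begin{itemize}
\item $\{x\notin e^\perp\}$ onto $\{x=e\}$,
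\item $\{x=f\}$ onto $\{x\in ef,\ x\ne e\}$,
\item $\{x=f,\ y\ne e\}$ onto $\{y=f',\ x\ne e\}$.
\end{itemize}
Hence
\begin{align}
5N(e)&=1-\textstyle\sum_{x\in e^\perp}N(x),\label{R1}\\
4\nu(f,e)&=\textstyle\sum_{x\in ef\setminus\{e,f\}}N(x),\label{R2}\\
N(f)-\nu(f,e)&=N(rf')-\nu(rf',re).\label{R3}
\end{align}
The function $N$ is constant on $\rho$--orbits. We name its values, and the orbits themselves, as follows.
\[
\begin{array}{c|ccccccccc}
\text{point}&s_1&d_+&(0,0,1)&(1,0,0)&(1,1,1)&(2,2,1)&(2,0,1)&(1,\pm2,1)&(1,\pm2,0)\\
\text{orbit size}&4&2&1&2&4&4&4&4&1\\
N&s&d&c&h&u&v&i&m_\pm&j_\pm
\end{array}
\]
Put $m=m_++m_-$ and $j=j_++j_-$. The line $s_1^\perp$ consists of points of kinds $s,s,d,m_+,m_-,v$, and
$d_+^\perp$ of points of kinds $s,s,c,h,i,i$. Of the six lines $e^\perp$, two pass through $c$, and one through
each point of kind $h,v,i$ or $m_\pm$. A star will denote the part of $N(x)$ carried by flags whose
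label $y$ is not a root. Let $\omega=\nu(c,d_+)$. Then \eqref{R2} and \eqref{R3} give
\[
\begin{aligned}
2\omega&=u+v,\quad c=c^*+2\omega,&\qquad h^*&=c^*+\omega,\quad m_-^*=v^*,\\
4(h-h^*)&=d+h+j,& 4(i-i^*)&=i+u+m,\\
4(m_+-m_+^*)&=i+u+v+j_-,& 4(m_--m_-^*)&=2u+m_++h,\\
4(v-v^*)&=u+i+m_-+j_+.
\end{aligned}
\]
Solving in turn, we find
\[
\begin{gathered}
m_-=4v-4v^*-u-i-j_+,\qquad m=3i-u-4i^*,\\
15i=17v+u-16v^*+16i^*+4m_+^*-4j_++j_-,\\
h=5m_--m-2u-4v^*,\qquad d=3h-j-2u-2v-4c^*.
\end{gathered}
\]
Since the total mass is one, \eqref{R1} gives
\[ 3s=d+c+2h+3m+4u+3v+4i+j,\qquad 3d=2s+h+4m+4u+4v+2i+j. \]
Therefore $7d=2c+7h+18m+20u+18v+14i+5j$, and in particular $d>0$. Substituting the values above,
\begin{align}
21v&=57u+72v^*+15c^*+17j_++12j_-+24m_+^*+32i^*,\label{veq}\\
d&=62u+\tfrac{296}5v^*+18c^*+\tfrac{46}3j_++15j_-+\tfrac{144}5m_+^*+\tfrac{100}3i^*.\label{deq}
\end{align}
Comparing coefficients shows that $\omega\le0.03\,d$ and $j+c^*\le d/15$. As
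$3(h+j)=d+4(j+c^*+\omega)$, we also have $h+j\le d/2$.

Let $z_k=\nu((1,0,0),(k,k,1))$ for $k=0,1,2$. Then $h^*=z_0+2z_1+2z_2$, and by $\vartheta$--invariance
$2z_0\le c^*$, $z_1\le u$ and $z_2\le v^*$. Since $h^*=c^*+(u+v)/2$, this gives $v\le3u+4v^*-c^*$. Now
\eqref{veq} gives $u+2v^*\ge6c^*$, and \eqref{deq} gives
\begin{equation}\label{upper}
d\ \ge\ 32.4\,u+195.6\,c^*\ \ge\ 32z_1+391z_0.
\end{equation}

We contradict \eqref{upper} by following some labels modulo $\pi^2$. Let $A$ be the set of flags whose
residue has $y=d_-$ and $x\ne c$, so that $\nu(A)=d-\omega$. The label of such a flag is
$(1,-1+O(\pi),\zeta\pi+O(\pi^2))$ for some $\zeta\in\Z_5$. The flags with $y=d_-$ are the images under
$\sigma_{d_-}^{-1}$ of those with $y=(*,1,\zeta)$. So those with $\zeta=0$ have mass $(2d+h+j)/5\le d/2$, and
\begin{equation}\label{zeta}
\nu(A\cap\{\zeta\neq0\})\ge d/2-\omega.
\end{equation}
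Apply to $A$ and $\rho A$ all the words
\[ D'\,\sigma_{\rho e}^{\,l'}\,\sigma_e^{\,l}\,D\qquad(l,l'\ge1,\ e\in\{s_1,\dots,s_4\}) \]
in which $D,D'$ are nonempty positive words in $\sigma_{d_\pm}$ and every letter acts by case (i) of
Lemma \ref{cases}. The rightmost letters of $D$ and $D'$ are forced, their other letters are free, and there are
two choices of $e$. Each letter multiplies mass by $1/5$, so the total factor is
$\frac13\cdot\frac24\cdot\frac14\cdot\frac13=\frac1{72}$.

Define $U=0$ if $D$ has one letter, and otherwise $U=-1$ or $1$ according as its two leftmost letters agree or
differ. Define $U'=0,1,-1$ similarly from the two rightmost letters of $D'$, with $1$ for agreement. Let $W=0$
if $l=1$ and $W=1$ otherwise, and define $W'$ from $l'$. Rotate so that $e=s_1$, and put
$\theta=(U-1\pm\zeta)/2$; the two signs come from the two choices of $e$. By \eqref{sigma} the label, modulo
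$\pi^2$ and scalars, becomes
\[
\begin{array}{ll}
\text{after }D:&\big((U-1)\pi/2,\ 1,\ \mp\zeta\pi/2\big),\\[2pt]
\text{after }\sigma_{s_1}^l:&\big(1+(\theta-1-W)\pi,\ 2,\ 1-(\theta+1+W)\pi\big),\\[2pt]
\text{after }\sigma_{s_4}^{l'}:&\big(1+(\theta-1-W)\pi,\ 1+(W'-\theta)\pi,\ 2-(1+W+W')\pi\big),\\[2pt]
\text{after }\sigma_{d_+}:&\big(-\pi/2,\ (W+W'-2\theta)\pi/2,\ 1\big).
\end{array}
\]
Put $\lambda=W+W'-2\theta+U'$. If $D'$ has further letters, the label ends as $(0,\pm\lambda\pi/2,1)$ or
$(\pm\lambda\pi/2,0,1)$, according as the leftmost letter is $\sigma_{d_+}$ or $\sigma_{d_-}$.

The resulting sets are disjoint. Indeed the residue of the point reveals the leftmost letter, so letters can be
stripped off one at a time. The process stops at the right place, since inside $D$ the label has residue of
kind $h$, which is not a root.

The final residue is $(d_\pm,c)$. Now apply $\sigma_{d_\mp}^{-1}$. This is the inverse of case (ii), so it preserves
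mass. The point acquires a residue of kind $h$, different for the two signs, and the label acquires the residue
$c+\frac12\lambda d_\mp$ or $c-\frac12\lambda d_\mp$. So the mass is counted by $z_0$ when $\lambda=0$, and by $z_1$ when
$\lambda=\pm2$.

Under the weights $5^{-\text{length}}$ the four variables are independent. The variables $U,U'$ take the values
$0,1,-1$ with probabilities $\frac35,\frac15,\frac15$, and $W,W'$ take $0,1$ with probabilities $\frac45,\frac15$. Hence
$1+W+W'-U+U'$ is congruent to $0,1,2,3,4$ with probabilities $105,225,190,75,30$ in $625$. Adding
$\pm\zeta$ gives the following, again out of $625$.
\[
\begin{array}{c|ccc}
&\zeta=0&\zeta=\pm1&\zeta=\pm2\\ \hline
P_0=\P(\lambda=0)&105&127.5&132.5\\
P_2=\P(\lambda=\pm2)&265&260&232.5\\
391P_0+16P_2&>45000&>54000&>54000
\end{array}
\]
We started from two copies of $A$, and there are two points of kind $h$, each in one flag of mass $z_0$ and two of
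mass $z_1$. Since $625\cdot72=45000$, it follows from \eqref{zeta} that
\[ 391z_0+32z_1\ \ge\ (d-\omega)+\tfrac15(d/2-\omega)\ \ge\ 1.06\,d. \]
This contradicts \eqref{upper} and proves Proposition \ref{lower}.\qed

\section{Positive words}

A {\em chain} is an element $w=\sigma_{e_1}\cdots\sigma_{e_N}\rho^k$ with $E(e_i,e_{i+1})\ne0$ for all $i$.
It has type $(N,0)$ and norm $q^N$, and both $w^{-1}$ and $\bar w$ have entries in $\O$. We say that it {\em expands}
a flag if each letter acts by case (i) of Lemma \ref{cases}. Let $\mathcal W$ be the monoid generated by $\rho^2$ and
\[
w_1=\sigma_{d_+},\qquad w_2=\rho^{-1}\sigma_{d_-}=\sigma_{d_+}\rho^{-1},\qquad
w_3=\rho\,\sigma_{d_-}\sigma_{s_3}=\sigma_{d_+}\sigma_{s_2}\rho .
\]
Its elements are chains which expand and preserve the set of flags whose point has residue $d_+$. The label of
such a flag has residue $(0,Y,1)$, where $Y$ ranges over the projective line over $\Z_5$. One checks that $w_1$ and $w_2$
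fix $Y$, while $\rho^2$ acts by $Y\mapsto-Y$ and $w_3$ by $Y\mapsto(3Y+1)/(Y-1)$. The last map is unipotent and fixes
$Y=2$. Together with its conjugate by $\rho^2$ it generates $PSL(2,5)$.

Every residue flag is expanded by a chain which moves its point to $d_+$, since the roots span and no root lies in
both $d_+^\perp$ and $d_-^\perp$. We may then adjust $Y$ by $\mathcal W$ and apply $\sigma_{s_1}$. Therefore:

\begin{lemma}\label{move}
Every residue flag can be carried, by a chain which expands it, to any prescribed residue flag whose point is $d_+$ or
$s_1$.
\end{lemma}

Let $V=\{y\in\O^3:\langle y,d_+\rangle=0\}$, and let $\Pi$ be the projection onto $V$ along $d_+$. Then
$\bar w_1^M\equiv\Pi$ modulo $\pi^M$.

\begin{lemma}\label{hol}
Let $k\in GL(V)$ be congruent to the identity modulo $\pi$. For every $M$ there is a $\phi\in\mathcal W$ such that
$\bar\phi$ is congruent modulo $\pi^M$ to a unit multiple of $k\Pi$.
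\end{lemma}

\begin{proof}
The maps $\Pi\bar w|_V$, for $w\in\mathcal W$, generate a semigroup in $PGL(2,\O)$ whose closure $H$ is a group. Inserting
$w_1^M$ around the factors realises every element of $H$ modulo $\pi^M$. The reduction of $H$ modulo $\pi$ contains
$PSL(2,5)$. In the coordinates $(y_2,y_3)$ on $V$, the word $w_2$ gives $\mathrm{diag}(\frac{1-\pi}{1+\pi},1)$, which is trivial
modulo $\pi$ but not modulo $\pi^2$. The Lie algebra $\mathfrak{sl}(2,\Z_5)$ is irreducible under $PSL(2,5)$, so $H$ covers the
first congruence quotient. This Lie algebra is also perfect, so commutators cover all later quotients.
\end{proof}

Put $c^+=(s_1,s_3)$ and $c^-=(s_3,s_1)$. These residue flags are opposite, and each is fixed by $\vartheta$. The following
lemma produces the incidences on which the proof depends.

\begin{lemma}\label{inc}
Given $D>3/2$ and $C>0$, there is a finite set $\Phi$ of chains with the following properties.
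\begin{enumerate}
\item[\rm(a)] Each $\gamma\in\Phi$ expands $c^+$ and moves its point to $d_+$. In particular
$|\langle y,\gamma x\rangle|=\|\gamma\|$ when $x$ and $y$ have residue $s_1$.
\item[\rm(b)] Let $\mu,\mu'$ be probabilities on the points with residue $s_3$, giving mass at most $Cq^{-Dj}$ to every ball
of radius $q^{-j}$. Then for every $m\geq1$ some $\gamma\in\Phi$ satisfies
\[ (\mu\times\mu')\{(x,y):|\langle y,\gamma^{-1}x\rangle|\le q^{-m}\}\ge q^{-m}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $\gamma=\gamma_L\,u\,\phi\,u'\gamma_R$ at random, depending on integers $n\ge M$. The fixed chain $\gamma_R$ expands
$c^+$ and carries it to $(d_+,(0,2,1))$. The fixed element $\gamma_L\in\mathcal W$ takes $Y=2$ to $Y=-1$. The words $u,u'$ are
independent and uniform among the products of $w_1,w_2,w_3$ having exactly $n$ letters. The number of these is comparable to
$(1+\sqrt2)^n$. Finally $\phi$ is chosen independently by Lemma \ref{hol}, with $k$ uniform in the congruence subgroup modulo
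$\pi^M$. Property (a) is clear.

Let $x,y$ have residue $s_3$. Then $\gamma^{-1}x$ and $\bar\gamma y$ have norm one. Put
\[ p_j=q^j(\mu\times\mu')\{|\langle y,\gamma^{-1}x\rangle|\le q^{-j}\}. \]
Since $E((0,-1,1),s_3)=0$, we have $p_1=q$. The functional $\langle\,\cdot\,,(\gamma_Lu)^{-1}x\rangle$ is nonzero on $V/\pi V$, and $k$
moves a point of $\P(V)$ uniformly within its residue class. Hence $\EE p_j=q$ for $j\le M$. We claim that for $j\geq2$
\begin{equation}\label{claim}
\EE|p_j-p_{j-1}|\le C'q^{-(D-3/2)j},
\end{equation}
where $C'$ depends only on $C$ if $j\le n$, and on $C$ and $M$ otherwise. Given this, choose $M$ large and then $n$ large. We get
$\EE p_m\ge1$ for all $m$, which proves (b).

Write $\gamma=\sigma_{e_1}\cdots\sigma_{e_N}\rho^k$. Lift $x$ and $y$ to vectors, multiplied by independent uniform units. Let $\chi$ be an additive
character of $K$ which is trivial on $\O$ but not on $t\O$. Then
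\[ p_j-p_{j-1}=(q^j-q^{j-1})\iint\chi(t^j\langle y,\gamma^{-1}x\rangle)\,d\mu\,d\mu'. \]
The integrand is a perfect pairing between the finite groups
\[ A=\O^3/\{x:\gamma^{-1}x\in\pi^j\O^3\},\qquad A'=\O^3/\{y:\bar\gamma y\in\pi^j\O^3\}, \]
which have order $q^{2j+\max(0,j-N)}$. Call an element {\em primitive} if $\pi^{j-1}$ does not kill it. The measures give
functions $f,f'$ on $A,A'$ supported on primitive elements. Subtract from $f$ its averages over the cosets of $\pi^{j-1}A$.
The result is still supported on primitive elements, as $j\ge2$. Its Fourier transform is the restriction of $\hat f$ to primitive
elements. So Cauchy--Schwarz and Plancherel give
\begin{equation}\label{CS}
|p_j-p_{j-1}|\le q^{-\max(0,j-N)/2}\sqrt{\mathcal E\mathcal E'},
\end{equation}
where $\mathcal E$ and $\mathcal E'$ are the sums of $|\hat f|^2$ and $|\hat f'|^2$ over primitive elements.

Put $\hat\mu(z)=\int\chi(t^j\langle z,x\rangle)d\mu$ for $z\in(\O/\pi^j)^3$. Then $\mathcal E$ is the sum of $|\hat\mu(z)|^2$ over the primitive
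$z$ in the image of $\bar\gamma$. The sum over all $z$ is $O(Cq^{(2-D)j})$, by Plancherel. Averaging over units shows that
$\hat\mu(z)=0$ unless $\langle z,s_3\rangle\in\pi\O$. Fix such a primitive $z$, and lift it to $\O^3$. We bound the probability that it lies in the image of
$\bar\gamma$.

If it does, then $|\bar\gamma^{-1}z|\le q^{\max(0,N-j)}$. Apply $\bar\sigma_{e_1}^{-1},\bar\sigma_{e_2}^{-1},\dots$ to $z$ in turn, and let $z_i$ be the
residue after $i$ steps. By \eqref{sigma} the norm stays equal to one so long as $e_{i+1}\in z_i^\perp$. Once this fails, the norm is
multiplied by $q$ at every remaining step. So $e_{i+1}\in z_i^\perp$ for all $i<\min(j,N)$. The line $z_i^\perp$ also contains the residue
$x_i\in e_i^\perp$ of $(\sigma_{e_1}\cdots\sigma_{e_i})^{-1}s_3$.

Inside $u$ and $u'$, the residue of the transported label $y$ is, up to rotation, $(0,2,1)$ or $(2,1,1)$. It is incident
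with $x_i$, which is therefore $(3,0,1)$ or $(2,-1,1)$ up to rotation. The lines containing two roots are the six lines $e^\perp$
and $Z=0$, and each of these four points lies on just one of them. For $x_i$ this line is $e_i^\perp$, which does not contain
$e_{i+1}$. Thus $e_{i+1}$ is the only root on $z_i^\perp$, and it is determined by $z$ and the earlier letters.

The letters determine the factors $w_1,w_2,w_3$, apart from the last one read in each of $u$ and $u'$. Since $1+\sqrt2>\sqrt q$, the probability in
question is $O(q^{-\min(j,N)/2})$ for each fixed $\phi$. The constant is absolute if $j\le n$, and otherwise depends on the length of
$\phi$. Hence $\EE(\mathcal E\mid\phi)=O(q^{(2-D)j-\min(j,N)/2})$.

The same bound holds for $\mathcal E'$, reading $\gamma$ from the right. Here a frequency $x'$ confines $e_i$ and the transported label to the line
$\{y:E(y,x')=0\}$. The one line with two roots through that label is $\{y:E(y,e_{i+1})=0\}$, which does not contain $e_i$. So again
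each letter is determined. Now \eqref{CS} gives \eqref{claim}.
\end{proof}

\section{Free semigroups}\label{free}

Call $g\in\Gamma$ {\em regular} if its type $(a,b)$ has $a,b>0$. Then $g$ and $\bar g$, scaled to have norm one, reduce to matrices of
rank one. Their images form a residue flag $F(g)$, and $F(g^{-1})$ describes their kernels. If $F(g^{-1})$ is opposite to $F(g')$,
then types add under the product $gg'$, and we have $F(gg')=F(g)$ and $F((gg')^{-1})=F(g'^{-1})$. We regard a line as a plane in $K^3$.

\begin{lemma}\label{lattice}
Let $g\in\Gamma$ be regular with $F(g^{-1})=c^-$, scaled to have elementary divisors $t^a,1,t^{-b}$. Let $\xi$ be a flag with residue
opposite to $c^-$, and let $g\xi$ consist of the point $\eta$ and the line $\ell$. Then
\[ g\O^3=t^a\O\eta+(\ell\cap\O^3)+t^{-b}\O^3 . \]
Moreover $g$ is determined by its type, $[\eta]_{a+b}$ and $[\ell]_b$.
\end{lemma}

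\begin{proof}
A Cartan decomposition of $g$ gives a most contracted flag, with residue $c^-$. Together with $\xi$ it defines a basis of $\O^3$
whose images have norms $q^a$, at most $1$, and $q^{-b}$. Comparing with $\det g$, we see that the normalised images form a basis of $\O^3$.
This gives the formula, and shows that the data determine $g\O^3$.

Two elements with the same lattice differ by an element of length zero which fixes $c^-$. Up to a scalar this is a constant isometry of
$E$. It commutes with $\rho$, because $E(y,x)=E(x,\rho^{-1}y)$. It fixes the point $s_3$, so it is scalar.
\end{proof}

Let $S_{a,b}$ be the set of regular elements of type $(a,b)$ with $F(g)=c^+$ and $F(g^{-1})=c^-$. By Lemma \ref{lattice}, a product of such
elements of prescribed types determines its factors. In particular $S_{a,a}$ generates a free semigroup.

\begin{lemma}\label{schottky}
$\limsup_a\frac1{2a}\log\#S_{a,a}=\delta$.
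\end{lemma}

\begin{proof}
Given $g\in\Gamma$, choose a flag at which $g$ and $\bar g$ attain their norms. Let $w$ be a chain which expands the image of this flag
and carries it to residue $c^+$; by Lemma \ref{move}, finitely many chains suffice for all $g$. The element
$\gamma_0=\sigma_{s_1}\sigma_{s_3}^{-1}$ lies in $S_{1,1}$. So norms multiply in $\gamma_0wg$, which is regular with $F=c^+$. Do the same on the right, using
$\rho^2c^+=c^-$. Thus bounded multiplications on both sides move every $g$ into some $S_{a,b}$, and so
$\limsup\frac1{a+b}\log\#S_{a,b}=\delta$. Finally, multiplication injects $S_{a,b}\times\vartheta S_{a,b}$ into $S_{a+b,a+b}$.
\end{proof}

Fix a $\vartheta$--invariant set $S\subset S_{a,a}$ with $\#S=q^{2\alpha a}$, and scale its elements to have determinant of absolute value one. Let
$(g_i)_{i\in\Z}$ be independent and uniform in $S$. Let $T$ be the shift and $\past$ the past $(g_i)_{i\le0}$. The flags
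\[ (\eta,\ell)=\lim g_1\cdots g_nc^+,\qquad(\eta^-,\ell^-)=\lim g_0^{-1}\cdots g_{-n}^{-1}c^- \]
exist and have residues $c^+$ and $c^-$. Let $L$ be the line joining $\eta$ and $\eta^-$.

Put $k=na$. The product $g_1\cdots g_n$ takes the basis $\eta,\ \ell\cap\ell^-,\ \eta^-$ at time $n$ to the same basis at time $0$, with factors of absolute
value $q^k,1,q^{-k}$. So in these bases it acts on points by $(1,X,Y)\mapsto(1,\pi^kX,\pi^{2k}Y)$, up to units. Here $X$ is a coordinate on the
pencil of lines through $\eta^-$. Consequently, once $\past$ and $g_1,\dots,g_n$ are given:
\begin{itemize}
\item[(F1)] $[\eta]_k$, $[\ell]_k$ and $[L]_k$ are determined, and $[\eta]_{2k}$ lies on a fixed line congruent to $\ell$ modulo $\pi^k$;
\item[(F2)] $[L]_{k+j}$ and $[L\circ T^n]_j$ determine each other;
\item[(F3)] for $j\le k$, $[\eta]_{k+j}$ and $[L\circ T^n]_j$ determine each other;
\item[(F4)] $[\eta]_{2k+j}$ determines $[\eta\circ T^n]_j$.
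\end{itemize}
Write $I(\cdot\mid\cdot)$ for conditional information, that is, minus the logarithm of the conditional probability of the value taken. Its mean is the
entropy $H(\cdot\mid\cdot)$.

\begin{proposition}\label{dim}
Suppose that $1<\alpha<3/2$. Then almost surely
\[ \lim_k\frac1kI([L]_k\mid\past)=1,\qquad\liminf_k\frac1kI([\eta]_k)\ge\alpha+\frac12 . \]
The second statement also holds for $\ell$, $\eta^-$ and $\ell^-$, and both hold with time reversed.
\end{proposition}

\begin{proof}
Everything proved for $\eta$ passes to $\ell$ by applying $\vartheta$, and to $\eta^-$ and $\ell^-$ by using $\rho^2S^{-1}\rho^2$. Let
\[ f_j=I(g_1\mid\past,[L]_{ja}),\qquad f_j'=I(g_1\mid[\eta]_{2ja}). \]
These converge almost surely to $f=I(g_1\mid\past,L)$ and $f'=I(g_1\mid\eta)$, and have integrable suprema. For any such sequence, the ergodic theorem of Maker and
Breiman \cite{Br} says that $\frac1n\sum_{i<n}f_{n-i}\circ T^i\to\EE f$, almost surely and in mean. Its proof applies equally with $f_{2n-i}$ in place of
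$f_{n-i}$. Put $\tau=2\alpha-\EE f/a$ and $\kappa=\EE f'/a$.

\smallskip
{\em Step 1: a dimension formula.} By (F1), (F2) and the chain rule,
\[ I([L]_k\mid\past)=2\alpha k-\sum_{i<n}f_{n-i}\circ T^i. \]
So $\frac1kI([L]_k\mid\past)\to\tau$. The same holds after composing with $T^n$, as one sees by subtracting the sum of $f_{2n-i}\circ T^i$ over $i<n$ from the sum
over $i<2n$. Write $G=(g_1,\dots,g_n)$ and $Z=[\eta]_{2k}$. By (F3),
\[ I(Z)=2\alpha k+I([L]_k\mid\past)\circ T^n-I(G\mid Z). \]
By (F4), the quantity $Q=\prod_{i<n}q^{-f'_{n-i}\circ T^i}$ is a function of $G$ and $Z$. For each value of $Z$, its sum over $G$ is at most one. Hence
$\EE(Q\,q^{I(G\mid Z)})\le1$. By Borel--Cantelli, almost surely $I(G\mid Z)\le-\log Q+2\log n$ for large $n$. Therefore
\begin{equation}\label{LY}
\liminf_k\frac1kI([\eta]_k)\ge\alpha+\frac{\tau-\kappa}2 .
\end{equation}

{\em Step 2: $\kappa\le\tau$.} The chain rule gives $H(G\mid\eta,\past)=\kappa k$. Now $\eta$ and $[\ell\cap\ell^-]_k$ determine $[\ell]_k$, and so determine $G$ by Lemma
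\ref{lattice}. Using $\vartheta$, we get
\[ \kappa k\le H([\ell\cap\ell^-]_k\mid\past)=H([L]_k\mid\past)=\tau k+o(k). \]

{\em Step 3: $\tau=1$.} Clearly $\tau\le1$. By Step 2, \eqref{LY} and Egorov's theorem, the laws of $\eta$ and $\eta^-$ have nonzero restrictions $\mu$ and $\mu^-$ which give mass
$O(q^{-\alpha'j})$ to balls of radius $q^{-j}$, for some $\alpha'>1$. Let $\Lambda$ run over the lines modulo $\pi^k$. Two points at distance $q^{-j}$ lie on $O(q^j)$ of them, so
$\sum\mu(\Lambda)^2$ and $\sum\mu^-(\Lambda)^2$ are bounded in $k$. The functions $q^k\mu^-(\Lambda)$ on the space of lines thus form an $L^2$--bounded martingale, and their
squares are uniformly integrable.

Suppose that $\tau<\tau'<1$, and call $\Lambda$ heavy if $\P([\eta]_k\in\Lambda)\ge q^{-\tau'k}$. The proportion of heavy lines is $O(q^{(\tau'-1)k})$. By Cauchy--Schwarz, the sum of
$\mu(\Lambda)\mu^-(\Lambda)$ over heavy lines tends to zero. But $\eta$ and $\eta^-$ are independent, and $[L]_k$ is heavy with probability tending to one by Step 1. This is a
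contradiction.

\smallskip
{\em Step 4: $\kappa=0$.} Suppose that $\kappa>0$. Let $\tilde G$ be a copy of $G$, conditionally independent of it given $Z$. Each of $G,\tilde G,Z$ determines $[\eta]_k$.
Conditional on $[\eta]_k$, the mutual information of $Z$ with $(G,\tilde G)$ is at most the sum of those with $G$ and with $\tilde G$. This says that
\[ H(Z\mid[\eta]_k)\ge2H(Z\mid G)-H(Z\mid G,\tilde G). \]
Here $H(Z\mid G)=k-o(k)$, by (F3) and Step 3.

Fix $l$. If $G$ and $\tilde G$ differ in their first $l$ letters, then by Lemma \ref{lattice} the two lines of (F1) are distinct modulo $\pi^{la}$. This leaves at most $q^{la}$
possibilities for $Z$. As $k\to\infty$, the probability that the first $l$ letters agree tends to $\EE\,q^{-\sum_{i<l}f'\circ T^i}$. This is small for large $l$, because $\kappa>0$. Hence
$H(Z\mid G,\tilde G)=o(k)$, and
\[ H([\eta]_{2k})-H([\eta]_k)\ge2k-o(k). \]
Summing along $k=2^ia$ gives $H([\eta]_{2k})\ge4k-o(k)$ for these $k$. But $H([\eta]_{2k})\le H(G)+k=(2\alpha+1)k$, and $\alpha<3/2$. So $\kappa=0$, and \eqref{LY} completes the proof.
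\end{proof}

\section{Completion of the proof for $p=5$}

We now prove Proposition \ref{gap}. Suppose that $1<\delta\le3/2$. By Lemma \ref{schottky} we may choose $S$ with $1<\alpha<\delta$ and $\alpha$ as close to $\delta$ as we please. Put
$D=\alpha+1/2$, and fix an integer $R$ so large that $\epsilon=1/R$ satisfies $D-\epsilon>3/2$. Let $n$ be a large multiple of $R$, and put $m=na$. The constants in $\ll$ do not depend on
$n$, and those in $O(\epsilon m)$ are absolute.

\begin{lemma}\label{tube}
There are a set $\Omega^-$ of pasts and a set $\Omega^+$ of futures, each of probability at least $1/2$, such that for all balls $Q$ of radius $q^{-j}$
\[ \P(\Omega^-,\ \eta^-\in Q)\ll q^{-(D-\epsilon)j},\qquad\P(\Omega^+,\ \ell\in Q)\ll q^{-(D-\epsilon)j}. \]
Moreover, if $j\le m$ and the line $\Lambda$ has residue different from that of $\ell^-$, then
\[ \P(\Omega^-,\ \eta^-\in Q,\ [\eta^-]_m\in\Lambda)\ll q^{-(D-1)j-m+O(\epsilon m)}. \]
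\end{lemma}

\begin{proof}
By Proposition \ref{dim} and Egorov's theorem, we have $I([\eta^-]_j)\ge(D-\epsilon)j-O(1)$ for all $j$ on a set of probability $3/4$. The same holds for $\ell$. This gives the first two
bounds.

We prove the last with time reversed, that is, for $\eta$. Let $k=\epsilon m$, and let $G_i$ consist of the first $in/R$ letters. By (F3) and Proposition \ref{dim}, the inequalities
\[ I([\eta]_{(i+1)k}\mid G_i)\ge(1-\epsilon)k\qquad(1\le i<R) \]
hold with probability tending to one. Add them to the definition of the set. The $i$th of them depends only on $G_{i+1}$. Given $G_i$, the class $[\eta]_{(i+1)k}$ lies on a line with the
residue of $\ell$, by (F1). So only one value of it can lie on $\Lambda$. Each stage therefore costs a factor $q^{-(1-\epsilon)k}$. Apply the ball estimate at the largest multiple of $k$ not
exceeding $j$, and multiply by these factors for the remaining stages.
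\end{proof}

Let $y$ be the label of $\ell$. Apply Lemma \ref{inc} to the laws of $\eta^-$ and $y$, conditioned on $\Omega^-$ and $\Omega^+$. We obtain a chain $\gamma$, from a finite set independent of $n$,
such that the event
\[ \mathcal A=\{\Omega^-,\ \Omega^+,\ |\langle y,\gamma^{-1}\eta^-\rangle|\le q^{-m}\} \]
has probability at least $q^{-m}/4$. Put $g=g_{-n+1}\cdots g_0$ and $g'=g_1\cdots g_n$, and consider the product $C=g\gamma g'$.

On $\mathcal A$ this product is short. We have $\|C\|\ll q^{2m}$. Lemma \ref{lattice} and its symmetric forms give $g^{-1}\O^3\subset t^m\O\eta^-+\O^3$ and $\bar g'\O^3\subset t^m\O y+\O^3$. Hence
$|\langle\bar g'v',\gamma^{-1}g^{-1}v\rangle|\le q^m$ for all $v,v'\in\O^3$, which says that $\|C^{-1}\|\le q^m$. Thus
\begin{equation}\label{short}
|C|\le3m+O(1).
\end{equation}
It remains to show that there are many different products.

\begin{lemma}\label{mult}
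Suppose that $g\gamma g'=\tilde g\gamma\tilde g'$, where $\tilde g,\tilde g'$ are also products of $n$ elements of $S$, and put $h=\tilde g^{-1}g$. Then $|h|=2j$ with $j\le m$, and $h$ confines
each of $\eta^-$ and $\ell$ to a ball of radius $O(q^{-j})$.
\end{lemma}

\begin{proof}
The points $\gamma g's_1$ and $\gamma\tilde g's_1$ have residue $d_+$, so they belong to flags opposite to $c^-$. They have a common image $w$ under $g$ and $\tilde g$ respectively. By Lemma
\ref{lattice} there are a basis $w,w',w''$ of $\O^3$ and a $\lambda\in\O$ such that
\[ g\O^3\text{ has basis }t^mw,\ w',\ \pi^mw'',\qquad\tilde g\O^3\text{ has basis }t^mw,\ w'+\lambda w'',\ \pi^mw''. \]
Let $b_1,b_2,b_3$ be the preimages under $g$ of the first basis. They form a basis of $\O^3$, and $[b_3]_m=[\eta^-]_m$. The lattice $h^{-1}\O^3$ has basis
$b_1,\ b_2+t^m\lambda b_3,\ b_3$. So $|h|=2j$, where $q^j=\max(1,|t^m\lambda|)$. The longest vectors of this lattice point along $\eta^-$ to within $q^{-j}$.

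Now exchange points and lines and argue with $\bar C^{-1}$; the condition $|\langle s_1,\gamma s_1\rangle|=\|\gamma\|$ of Lemma \ref{inc}(a) supplies the same transversality on this side. We find that
$\tilde g'g'^{-1}=\gamma^{-1}h\gamma$ determines $\ell$ to within $q^{-|\gamma^{-1}h\gamma|/2}=O(q^{-j})$.
\end{proof}

On $\mathcal A$ the class $[\eta^-]_m$ lies on the line $\gamma\ell$. This line contains $\gamma\eta$, whose residue $d_+$ is not on $s_1^\perp$, so Lemma \ref{tube} applies to it. Fix $h$ of length $2j$.
Conditioning on the future, we see that the probability of $\mathcal A$ together with the two constraints of Lemma \ref{mult} is
\[ \ll q^{-(D-\epsilon)j}\,q^{-(D-1)j-m+O(\epsilon m)}=q^{-2\alpha j-m+O(\epsilon m)}. \]
There are $\ll q^{(2\delta+\epsilon)j}$ such elements $h$. The triple $g,g',h$ determines $\tilde g$ and $\tilde g'$, and any given pair of words has probability $q^{-4\alpha m}$. So two independent
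samples both lie in $\mathcal A$ and give the same product with probability
\[ \ll q^{-4\alpha m-m+2(\delta-\alpha)m+O(\epsilon m)}. \]
Since $\P(\mathcal A)^2\gg q^{-2m}$, Cauchy--Schwarz shows that the number of values of $C$ on $\mathcal A$ is
\[ \gg q^{(4\alpha-1-2(\delta-\alpha))m-O(\epsilon m)}. \]
Compare this with \eqref{short}, and let $n\to\infty$ and then $\epsilon\to0$. We get $3\delta\ge4\alpha-1-2(\delta-\alpha)$. Letting $\alpha\to\delta$ gives $\delta\le1$, a contradiction. This proves Proposition
\ref{gap}, and with it Theorem \ref{main}.\qed

\section{The case $p\ge7$}\label{large}

With \cite{CL1,CL2}, Theorem \ref{main} shows that the image has finite index for every prime $p\le5$. Our argument gives no bound for the index at $p=5$. For $p\ge7$ we have
decided neither the finiteness of the index nor the faithfulness of the representation.

There is a reason to expect a change at this point. The number of normal forms of length $n$ in the generators of \cite{BKL} grows like $4.84^n$. This is close enough to $5^n$ that a few
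cancellations push $\delta$ above one, which is what Section \ref{link} detects. It is far below $7^n$, and the searches of \cite{GWY} found no kernel modulo $7$. This is only a
heuristic, but it suggests a sharper form of the question of Cooper and Long.

\begin{question}
Is $\beta_4\otimes\Z_p$ faithful for every prime $p\ge7$?
\end{question}

\begin{thebibliography}{99}\small
\bibitem{BHV} B Bekka, P de la Harpe, A Valette, {\em Kazhdan's property (T)}, Cambridge University Press (2008).
\bibitem{BBB} V Bharathram, J S Birman, T E Brendle, {\em The Burau representation of the braid group is faithful for $n=4$}, arXiv:2607.05283.
\bibitem{Bi} S Bigelow, {\em The Burau representation is not faithful for $n=5$}, Geom. Topol. 3 (1999) 397--404.
\bibitem{BKL} J Birman, K H Ko, S J Lee, {\em A new approach to the word and conjugacy problems in the braid groups}, Adv. Math. 139 (1998) 322--353.
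\bibitem{Br} L Breiman, {\em The individual ergodic theorem of information theory}, Ann. Math. Statist. 28 (1957) 809--811.
\bibitem{BW} K-U Bux, K Wortman, {\em Finiteness properties of arithmetic groups over function fields}, Invent. Math. 167 (2007) 355--378.
\bibitem{CPZ} A Cohen, C Pohoata, D Zakharov, {\em Lower bounds for incidences}, Invent. Math. (2025).
\bibitem{CL1} D Cooper, D D Long, {\em A presentation for the image of $\mathrm{Burau}(4)\otimes Z_2$}, Invent. Math. 127 (1997) 535--570.
\bibitem{CL2} D Cooper, D D Long, {\em On the Burau representation modulo a small prime}, Geom. Topol. Monogr. 1 (1998) 127--138.
\bibitem{FH} D-J Feng, H Hu, {\em Dimension theory of iterated function systems}, Comm. Pure Appl. Math. 62 (2009) 1435--1500.
\bibitem{FO} M Fr\c aczyk, H Oh, {\em Zariski-dense non-tempered subgroups in higher rank of nearly optimal growth}, preprint (2024).
\bibitem{GWY} J Gibson, G Williamson, O Yacobi, {\em 4-strand Burau is unfaithful modulo 5}, J. Exp. Math. 1 (2025) 36--50.
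\bibitem{HS} M Hochman, P Shmerkin, {\em Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012) 1001--1059.
\bibitem{LL} F Ledrappier, P Lessa, {\em Exact dimension of Furstenberg measures}, arXiv:2105.11712.
\bibitem{Le} D Lee, {\em Salter's question on the image of the Burau representation of $B_4$}, arXiv:2412.11853.
\bibitem{LPX} J Li, W Pan, D Xu, {\em On the dimension of limit sets on $\mathbb P(\mathbb R^3)$ via stationary measures: the theory and applications}, arXiv:2311.10265.
\bibitem{Ma} I G Macdonald, {\em Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras (1971).
\bibitem{Oh} H Oh, {\em Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002) 133--192.
\bibitem{Or} T Orponen, {\em On the dimension and smoothness of radial projections}, Anal. PDE 12 (2019) 1273--1294.
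\bibitem{Qu} J-F Quint, {\em Mesures de Patterson--Sullivan en rang sup\'erieur}, Geom. Funct. Anal. 12 (2002) 776--809.
\bibitem{Ra} A Rapaport, {\em Exact dimensionality and Ledrappier--Young formula for the Furstenberg measure}, arXiv:2007.06326.
\bibitem{Sq} C C Squier, {\em The Burau representation is unitary}, Proc. Amer. Math. Soc. 90 (1984) 199--202.
\end{thebibliography}

\end{document}
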